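\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage{amsfonts}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\ddb}{\partial\overline{\partial}}
\newcommand{\tr}[2]{\mathrm{tr}_{#1}{#2}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\numberwithin{equation}{section}

\begin{document}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{The Kobayashi pseudometric and the core}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local-global principle for projective families of Campana-special manifolds over compact bordered Riemann surfaces: if local sections exist everywhere, then there are holomorphic sections with arbitrary jets at finitely many points. It follows that the Kobayashi pseudometric of every projective manifold is the pullback of an explicit pseudometric on its core, in line with a conjecture of Campana. The proof combines a variational argument on holomorphic discs with the recent theorem on the existence of good minimal models.
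\end{abstract}
\maketitle

\section{Introduction}
The Kobayashi pseudometric $k_X$ of a complex manifold $X$ assigns to a tangent vector $v$ the infimum of the numbers $c>0$ for which some holomorphic map $f$ from the unit disc $\D$ to $X$ has $cf'(0)=v$. Integrating it gives the Kobayashi pseudodistance $d_X$. These invariants are easy to define and can rarely be computed. Here we ask which part of a projective manifold they depend on.

When they are nondegenerate, the canonical bundle is positive. For compact K\"ahler manifolds with negative holomorphic sectional curvature, the ampleness of $K_X$ is due to Wu-Yau \cite{WY} and Tosatti-Yang \cite{TY}. It has now been proved for all compact hyperbolic K\"ahler manifolds by OpenAI \cite{O1}, and without the K\"ahler assumption by Qin-Tian \cite{QT}.

For manifolds which are not hyperbolic, the expected picture is due to Campana \cite{Ca}. A projective manifold $X$ is \emph{special} if for every $d>0$ no rank one subsheaf of $\Omega^d_X$ has Iitaka dimension $d$. Rationally connected manifolds and manifolds of Kodaira dimension zero are special. Every projective manifold has a rational fibration $c:X\dashrightarrow C$, its \emph{core}, whose very general fibers are special and whose base is an orbifold of general type. Campana conjectured \cite[\S 9]{Ca} that $d_X$ is pulled back from this orbifold. To bound $d_X$ from above in this way, one has to lift a given large disc from $C$ to $X$. Our main result says that the only obstruction to doing so is local.

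\begin{theorem}\label{main}
Let $B$ be an open Riemann surface, and let $\mathcal X\subset B\times\mathbb P^N$ be a closed analytic subspace such that all but countably many fibers of $\mathcal X\to B$ are special manifolds. Assume that there is a holomorphic section near each point of $B$. Then for every open set $U\Subset B$, every $k\geq 0$, and any germs of sections at finitely many distinct points of $U$, there is a holomorphic section over $U$ which has the same $k$-jets as these germs.
\end{theorem}

In other words, special varieties satisfy the Hasse principle and weak approximation over the field of meromorphic functions on a compact bordered Riemann surface. The germs may be placed on singular fibers.

To state the consequences, let $p:X\to Z$ be a fibration between projective manifolds, that is, a surjective morphism with connected fibers. For a prime divisor $D\subset Z$ let $m_D$ be the least multiplicity in $p^*D$ of a component which maps onto $D$, and put
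\begin{equation}\label{base}
\Delta_Z=\sum_D\left(1-\frac1{m_D}\right)D.
\end{equation}
Call a holomorphic map $g:\D\to Z$ \emph{liftable} if it lifts to $X$ near each point of $\D$. On a Zariski open set $Z^\circ\subset Z$, define $k_p$ in the same way as $k_Z$, using only liftable discs. Let $d_p$ be the largest pseudodistance on $Z^\circ$ such that $d_p(g(a),g(b))\leq d_\D(a,b)$ whenever $g$ is liftable and $g(a),g(b)\in Z^\circ$.

\begin{corollary}\label{cor}
If the very general fiber of $p$ is special, then over a dense Zariski open set $Z^\circ$ we have
$$k_X=p^*k_p,\qquad d_X=p^*d_p.$$
If $\Delta_Z=0$, then $k_p=k_Z$ on $Z^\circ$, and $d_X=p^*d_Z$ on all of $X$. If $Z$ is a curve and $\deg(K_Z+\Delta_Z)>0$, then $k_p$ is the Poincar\'e metric of the orbifold $(Z,\Delta_Z)$.
\end{corollary}

Applied to a smooth model of the core, this gives:

\begin{corollary}\label{cor2}
Let $X$ be any projective manifold, with core $c:X\dashrightarrow C$. Then $k_X=c^*k_c$ and $d_X=c^*d_c$ on a dense Zariski open subset of $X$.
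\end{corollary}

For rationally connected fibers, sections exist even over compact curves, by Graber-Harris-Starr \cite{GHS}. Approximation by sections of such families is studied in \cite{HT, BW, CW, DGX}. For Calabi-Yau fibers the algebraic existence theorem is false. Earlier analytic results in that direction include \cite{CW} (elliptic fibrations), \cite{KLV} (vanishing of $d_X$ for K3 surfaces and many hyperk\"ahler manifolds) and \cite{O3} (the Oka property of K3 surfaces).

From \cite{O1} we take the use of extremal discs with an area penalty, their regularity by dilation, and their second variation along frames which are unitary on the boundary; see also Iwai's account \cite{Iw}. A Green energy is used to prevent bubbling in \cite{QT}. To these we add the following idea. We minimize the distance from the projection of a disc to the disc that we want to lift, and charge only a small multiple of the \emph{logarithm} of the area. The concavity of the logarithm makes the first variation of this charge negligible, while the volume form on the fibers shows that the projection can still be moved in every direction.

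\begin{remark}\label{mmp}
We use the recent theorem of \cite{O2} that every complex projective klt pair $(Y,\Delta)$ with $K_Y+\Delta$ pseudoeffective has a good minimal model. It enters only in Lemma \ref{tower}, and only in dimensions up to that of the fibers. It is classical in dimensions up to three.
\end{remark}

\begin{remark}
Campana phrased his conjecture in terms of discs whose orders of contact with each $D$ are at least $m_D$. Local liftability is in general a finer condition, and it is with this condition that we prove the formula. By Corollary \ref{cor}, the two pseudodistances agree when $\Delta_Z=0$ and when the base is a curve of general type in the orbifold sense. The other half of the conjecture, that $d_c$ is generically a distance, is a statement of Green-Griffiths-Lang type which we do not address.
\end{remark}

\begin{remark}
Our sections come with no area bound. So we do not obtain sections over all of $B$, nor entire curves, and we do not settle whether special manifolds are Oka-1 \cite[Conjecture 10.1]{ADGWX}.
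\end{remark}

\section{Proof of the main theorem}

In this section we deduce the results of the introduction from an analytic statement, whose proof is postponed to Section \ref{analysis}.

Let $B\subset\C$ be a disc and $\Sigma\subset B$ a nonempty finite set. Let $\pi:\Y\to B$ be a proper holomorphic map from a K\"ahler manifold of dimension $n\geq2$. Let $D=\sum(1-1/m_i)D_i$, with integers $m_i\geq 2$, and let $E\geq0$ be an integral divisor, such that $D+E$ has simple normal crossing support. We regard $\Y$ as an orbifold, with local coordinate $y_i^{1/m_i}$ across $D_i=\{y_i=0\}$. All tensors and metrics on $\Y$ are smooth in the orbifold sense, and $K_\Y$ includes $D$. A holomorphic map $f$ from a disc to $\Y$ is an \emph{orbifold map} if its image is not contained in $D$ and each $f^*D_i$ is divisible by $m_i$.

\begin{proposition}\label{key}
Assume the following.
\begin{itemize}
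\item[(a)] Over $B\setminus\Sigma$ the fibers are connected, and $\pi$ is a submersion on $\Y$ and on each stratum of $D+E$.
\item[(b)] For each compact $K\subset B\setminus\Sigma$, the bundle $\mathcal O(E)$ has a metric whose curvature has at least two negative eigenvalues on $\ker d\pi$ at each point of $E\cap\pi^{-1}(K)$.
\item[(c)] For some $m,N\geq1$ there are finitely many meromorphic sections $\sigma_i$ of $K_\Y^{-m}$, with poles bounded by $NE$, such that $\sum|\sigma_i|^2$ has a positive lower bound over each compact subset of $B\setminus\Sigma$.
\item[(d)] For each $b\in\Sigma$ we are given a component $C_b$ of $\pi^{-1}(b)$, of multiplicity one and disjoint from $D+E$.
\end{itemize}
Then over every disc $B'\Subset B$ containing $\Sigma$ there is an orbifold section of $\pi$ which avoids $E$ and meets every $C_b$.
\end{proposition}

An \emph{arc} will be a germ of a holomorphic curve. The next lemma puts singular log Calabi-Yau and log Fano fibrations into the setting above.

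\begin{lemma}\label{step}
Let $q:Y\to Z$ be a fibration of normal projective varieties, of relative dimension $d\geq1$. Let $\Delta=\sum(1-1/m_i)D_i$ be such that $(Y,\Delta)$ is klt and $-(K_Y+\Delta)$ is $q$-semiample. Let $W\subset Y$ be a closed set of codimension at least two which contains the singular points of $Y$ and of the support of $\Delta$. Then there is a dense Zariski open set $Z^\circ\subset Z$ with the following property.

Let $g:B\to Z$ be holomorphic on a disc, and let $\Sigma\supset g^{-1}(Z\setminus Z^\circ)$ be finite and nonempty. For each $b\in\Sigma$ let $y_b$ be an arc which lifts $g$ near $b$ and is not contained in $W\cup\Delta$. Then, for every $k$, on each disc $B'\Subset B$ containing $\Sigma$ there is a lift $y$ of $g$ which has the same $k$-jets as the $y_b$, and which outside $\Sigma$ avoids $W$ and meets each $D_i$ with multiplicities divisible by $m_i$.
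\end{lemma}
\begin{proof}
Blow up $W$ and resolve. We get a smooth $\mu:\tilde Y\to Y$, an isomorphism off $W$, such that $\mu^{-1}(W)$ is the support of an effective divisor $E$ with $-E$ $\mu$-ample, and $E+\mu_*^{-1}\Delta$ has simple normal crossing support. Put $D=\mu_*^{-1}\Delta+(1-1/M)E_{\rm red}$. Since the pair is klt, for $M$ large
$$K_{\tilde Y}+D=\mu^*(K_Y+\Delta)+E',$$
with $E'\geq0$ supported on $E$. Choose $Z^\circ$ smooth and affine, such that over $Z^\circ$:
\begin{itemize}
\item $\tilde Y$ and all strata of $D$ are smooth;
\item there is a filtration $W=W_0\supset W_1\supset\cdots$ by closed sets, with each $W_j\setminus W_{j+1}$ smooth of relative dimension at most $d-2$.
\end{itemize}

Pull back $\tilde Y$ to $B\setminus\Sigma$, take the closure in $B\times\tilde Y$, and after shrinking $B$ take a log resolution $\Y$ which changes only the fibers over $\Sigma$. We keep the names $D$ and $E$ for the closures of their pullbacks over $B\setminus\Sigma$. Each $y_b$ is a germ of a section of $\Y$. As in \cite{HT}, blow up the point where it meets the fiber over $b$, repeat this many times, and let $C_b$ be the last exceptional divisor. Then (d) holds, and any section which meets $C_b$ has the same $k$-jet as $y_b$. Condition (a) is clear. For (c), take sections which generate $-m(K_{Y/Z}+\Delta)$ over $Z^\circ$. They give meromorphic sections of $K_\Y^{-m}$, whose common divisor over $B\setminus\Sigma$ is $-mE'$. We clear their poles over $\Sigma$ by multiplying by a polynomial.

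It remains to check (b), by a standard construction (cf.\ \cite{De}). Embed $Y$ in $Z\times\mathbb P^{N'}$ and let $\omega_0$ be the Fubini-Study form. Since $-E$ is $\mu$-ample, $\mathcal O(E)$ has a metric whose curvature $\theta_0$ satisfies $A\mu^*\omega_0-\theta_0>0$ in the vertical directions, for some $A>0$. We arrange this in the orbifold sense by adding to the weight a small multiple of $\sum|s_i|^{2/m_i}$, where the $s_i$ define the components of $D$.

We claim that there is a smooth function $\vp$ on $Z^\circ\times\mathbb P^{N'}$ such that, at each point of $W$ over $g(K)$, the form $\ddb\vp-A\omega_0$ is positive on a subspace of $T\mathbb P^{N'}$ of codimension at most $d-2$. Suppose that $\vp$ has this property along $W_{j+1}$, and hence near it. Let $\vp_j$ be the sum of the squared norms of generators of the ideal of $W_j$. Along $W_j$ the form $\ddb\vp_j$ is semipositive, and along $W_j\setminus W_{j+1}$ its vertical kernel has dimension at most $d-2$. So adding a large multiple of $\vp_j$ to $\vp$ gives the property along $W_j$. The claim follows by descending induction on $j$.

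The preimage under $d\mu$ of such a subspace has dimension at least two in the vertical tangent space, and $\theta_0-\ddb(\vp\circ\mu)$ is negative on it. This gives (b) over $K$, and we extend the metric to $\Y$ arbitrarily. Proposition \ref{key} now gives the lift.
\end{proof}

From now on $p:X\to Z$ is a fibration between projective manifolds, whose fibers are special over a Zariski dense subset of $Z$. If $X\dashrightarrow Y$ is a rational fibration onto a normal variety, we define $\Delta_Y$ by \eqref{base}, using any smooth model of $X$ on which the map is a morphism. It does not depend on the model, and it is preserved by birational contractions of $Y$.

\begin{lemma}\label{tower}
There are rational fibrations $X\dashrightarrow Y_i$ over $Z$, for $0\leq i\leq r$, with $Y_0$ birational to $X$ and $Y_r=Z$, such that for $i<r$ the following holds. The pair $(Y_i,\Delta_{Y_i})$ is klt, and there is a fibration $q_i:Y_i\to Z_i$ of positive relative dimension such that $-(K_{Y_i}+\Delta_{Y_i})$ is $q_i$-semiample and $X\dashrightarrow Z_i$ is birationally the same as $X\dashrightarrow Y_{i+1}$.
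\end{lemma}
\begin{proof}
Let $X\dashrightarrow Y$ be a rational fibration over $Z$, with $d=\dim Y-\dim Z>0$. By flattening and resolution (cf.\ \cite[\S1]{Ca}), we can choose smooth models $q:X'\to Y$ such that $Y\to Z$ is a morphism, $\Delta_Y$ has simple normal crossing support, and every divisor of $X'$ whose image in $Y$ has codimension at least two is exceptional over $X$. These properties pass to the fibers over a general point $z\in Z$.

Sections of $l(K_{Y_z}+\Delta_{Y_z})$ pull back to sections of $(\Omega^d_{X'_z})^{\otimes l}$ which are regular along every divisor not exceptional over $X_z$. Indeed, $x^{-a(1-1/m_D)}d(x^a)$ has no pole when $a\geq m_D$. These sections lie in the $l$-th power of one saturated rank one subsheaf of $\Omega^d_{X_z}$. Since we can take $X_z$ special, $K_Y+\Delta_Y$ is not big over $Z$.

If it is not pseudoeffective over $Z$, then by \cite[Corollary 1.3.3]{BCHM} a birational contraction of $Y$ is a Mori fiber space over $Z$. Otherwise the very general fiber has a good minimal model, by the theorem quoted in Remark \ref{mmp}. By \cite[Theorem 2.12]{HX} the pair then has a good minimal model over $Z$, and we take its relative Iitaka fibration. In both cases we get a fibration as required, whose base has smaller dimension than $Y$. We start with $Y=X$ and iterate.
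\end{proof}

We also need a form of Hensel's lemma.

\begin{lemma}\label{hensel}
Let $q:X'\to Y$ be a surjective morphism of projective varieties, with $X'$ smooth, which factors through a resolution of $Y$. Let $Y^\circ$ be a Zariski open set over which the resolution is an isomorphism and $q$ is smooth. Let $f$ be an arc in $X'$ such that $qf$ meets $Y^\circ$. For every $k$ there is $k'$ such that each arc with the same $k'$-jet as $qf$ has a lift with the same $k$-jet as $f$. The lift can be chosen to meet any given Zariski open set which is dense in the fibers over $Y^\circ$.
\end{lemma}
\begin{proof}
Any given jet of the lift to the resolution is determined by a long enough jet in $Y$, so we may assume that $Y$ is smooth. Choose coordinates $(x',x'')$ on $X'$ such that $\det(\partial q/\partial x')$ does not vanish identically along $f$. Replace the component $x''(z)$ of $f$ by $x''(z)+z^{k'+1}\tau$. For $k'$ large, Tougeron's implicit function theorem lets us solve for $x'$, with the same $k$-jet as before. For fixed small $z\neq0$, these lifts fill an open subset of the fiber as $\tau$ varies.
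\end{proof}

\begin{proposition}\label{lift}
There is a dense Zariski open set $Z^\circ\subset Z$, over which $p$ is smooth, with the following property. Let $g$ be a holomorphic map to $Z$, defined near $\ov\D$, which meets $Z^\circ$ and lifts to $X$ near each point of $\ov\D$. Given $k$ and local lifts at finitely many points of $\ov\D$, there is a lift of $g$ near $\ov\D$ with the same $k$-jets.
\end{proposition}
\begin{proof}
Take the $Y_i$ of Lemma \ref{tower}. Choose a smooth model $X'\to X$ with morphisms $p_i:X'\to Y_i$, each of which factors through a resolution of $Y_i$. By generic smoothness, there is a closed set $W_i\subset Y_i$ as in Lemma \ref{step} such that every $y\notin W_i$ has a preimage at which $p_i$ has the following form. If $y\notin\Delta_{Y_i}$, it is a submersion. If $y$ lies on a component $D=\{y_1=0\}$ of $\Delta_{Y_i}$, it is $(x_1^{m_D},x_2,\dots,x_{\dim Y_i})$ in suitable coordinates. So an arc through a point outside $W_i$ lifts to $X'$ if its contact with each $D$ is divisible by $m_D$.

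Choose successively dense Zariski open sets $Y_i^\circ\subset Y_i\setminus(W_i\cup\Delta_{Y_i})$, as in Lemma \ref{hensel} for $p_i$. We require that $p_0$ and $X'\to X$ be isomorphisms over $Y_0^\circ$. We also require that $Y_{i+1}^\circ$ be identified with a subset of the open set $Z_i^\circ$ given by Lemma \ref{step}, and that $p_i^{-1}(Y_i^\circ)$ be dense in each fiber of $p_{i+1}$ over it. Let $Z^\circ=Y_r^\circ$, shrunk so that $p$ is smooth over it and $X'\to X$ is birational on each fiber. By Lemma \ref{hensel}, we may perturb the local lifts of $g$, keeping their $k$-jets, so that they lift to $X'$.

We may assume that there is at least one marked point. By descending induction we construct lifts $g_i$ of $g$ to $Y_i$, defined near $\ov\D$, such that $g_i$ meets $Y_i^\circ$, lifts locally to $X'$ everywhere, and has local lifts with the given $k$-jets at the marked points. We start with $g_r=g$.

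Given $g_{i+1}$, view it as a map from a disc $B\supset\ov\D$ to $Z_i$. Let $\Sigma$ consist of the marked points and the points not mapped into $Y_{i+1}^\circ$; it is finite after shrinking $B$. At each $b\in\Sigma$ take a local lift $f_b$ to $X'$, with the given jet if $b$ is marked. By Lemma \ref{hensel} we can assume that $p_if_b$ meets $Y_i^\circ$. Lemma \ref{step} gives a lift $g_i$ which agrees with $p_if_b$ to arbitrarily high order at each $b\in\Sigma$. It lifts locally to $X'$ outside $\Sigma$ by the choice of $W_i$. At the points of $\Sigma$ it lifts locally, with the $k$-jets of the $f_b$, by Lemma \ref{hensel}. This completes the induction.

Finally, $g_0$ has a unique lift to $X'$, and its image in $X$ is the map we want.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a compact connected $M\supset U$ with real analytic boundary, and let $F$ be the field of meromorphic functions near $M$. Near $M$, the family is defined by finitely many homogeneous polynomials with holomorphic coefficients. So it defines a smooth projective variety $X_F$ over $F$. Sections near $M$ are the $F$-points of $X_F$. Germs of sections at $b$ are its points over the field $F_b$ of convergent Laurent series, and jets define the $b$-adic topology on them.

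By Ahlfors \cite{Ah} there is a finite holomorphic map $a:M\to\ov\D$, which extends across the boundary. It makes $F$ a finite extension of the corresponding field $F_0$ of $\ov\D$. The Weil restriction of $X_F$ to $F_0$ is smooth and projective. Its $F_0$-points are $X_F(F)$, and its local points at $z$ are $\prod_{a(b)=z}X_F(F_b)$. Its fiber over a general $z$ is $\prod_{a(b)=z}\mathcal X_b$, and products of special manifolds are special \cite[\S3]{Ca}. So we may assume that $M=\ov\D$.

The coefficients of the equations then give a map $g$ from a neighborhood of $\ov\D$ to an affine space. Over the Zariski closure of its image, the same equations define an algebraic family. Compactifying and resolving, we get a fibration $p:X\to Z$ of projective manifolds and a Zariski dense map $g$ to $Z$, such that $X_F$ is the pullback of the generic fiber of $p$. The special fibers lie over a Zariski dense set, and $g$ meets $Z^\circ$. The theorem follows from Proposition \ref{lift}.
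\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor} and \ref{cor2}]
We use two standard facts about a map from a neighborhood of $\ov\D$ to a complex manifold \cite[\S8.8]{F2}. Its values at finitely many points can be moved independently by small perturbations. It can also be perturbed off an analytic set of codimension two, keeping its jets at finitely many points which are not mapped into that set.

Take $Z^\circ$ from Proposition \ref{lift}. Discs in $X$ project to liftable discs, so $k_X\geq p^*k_p$. A Kobayashi chain joining two points of $p^{-1}(Z^\circ)$ can be perturbed so that its junctions lie over $Z^\circ$, so $d_X\geq p^*d_p$. Conversely, let $g$ be a liftable disc, possibly constant. Where $g$ meets $Z^\circ$, it has local lifts with any compatible value and derivative, because $p$ is a submersion there. By Proposition \ref{lift} these are realized by a lift on $\{|z|<r\}$, for each $r<1$. Letting $r\to1$ gives the opposite inequalities.

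If $\Delta_Z=0$, then every disc which avoids a certain set of codimension two is liftable. So $k_p=k_Z$ and $d_p=d_Z$ on $Z^\circ$, after shrinking $Z^\circ$, and $d_X=p^*d_Z$ everywhere by continuity. If $Z$ is a curve, then the uniformization of $(Z,\Delta_Z)$ is liftable, and every nonconstant liftable disc has multiplicity at least $m_D$ over each point $D$. The Ahlfors-Schwarz lemma identifies $k_p$.

For Corollary \ref{cor2}, choose a smooth model $X'\to X$ on which the core is a morphism to a smooth base. Since discs in $X$ can be moved off a set of codimension two, the Kobayashi pseudometrics and pseudodistances of $X$ and $X'$ agree where the two manifolds are isomorphic. We apply Corollary \ref{cor} to $X'$.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{analysis}

We shrink $B$ slightly, so that $\Y$ has an orbifold K\"ahler metric $\omega$ and all the data extend across $\partial B$. By a \emph{disc} we now mean an orbifold map $f:\D\to\Y$. It is \emph{admissible} if $\pi f$ takes each value $b\in\Sigma$ exactly once, counting multiplicity, and $f$ lies on $C_b$ at that point. Since $f$ then meets only one component of the fiber, the last condition is both open and closed. An admissible disc is \emph{good} if it extends holomorphically near $\ov\D$ and avoids $E$ on $\ov\D$. Let $\T=\partial\D$.

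\begin{lemma}\label{onestep}
Let $\gamma:\ov\D\to B$ be continuous, injective, and holomorphic in $\D$, with $\Sigma\subset\gamma(\D)$ and $\dist(\gamma(\T),\Sigma\cup\partial B)>2\delta$. If some good disc has $\sup|\pi f-\gamma|<\delta$, then there are good discs with $\sup|\pi f-\gamma|$ arbitrarily small.
\end{lemma}

The proposition follows quickly from this. By (d) there are local sections through the $C_b$ which avoid $D+E$. By (a) we can join them by sections over arcs, still avoiding $D+E$, so that the small discs and the arcs form a tree. Mergelyan's theorem for sections of a submersion \cite[\S3.8]{F2} then gives a holomorphic section near the closure of an analytic Jordan domain $\Omega_0\supset\Sigma$, which avoids $D+E$ and meets every $C_b$.

The concentric circles of the conformal annulus $B\setminus\ov\Omega_0$ bound Jordan domains $\Omega_t$ which exhaust $B$. Their normalized Riemann maps $\gamma_t$ depend continuously on $t$ in the uniform norm, and on a compact interval of $t$ we can use a single $\delta$. Finitely many applications of Lemma \ref{onestep} therefore give a good disc $f$ with $\pi f$ as close as we like to $\gamma_t$, where $\Omega_t\Supset B'$. By Rouch\'e's theorem $\pi f$ has an inverse on $B'$, and $f\circ(\pi f)^{-1}$ is the required section.

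\medskip

Before proving the lemma we fix notation. We view real $(1,1)$-forms as Hermitian forms, and write $\ddb u$ for the complex Hessian. Integrals over $\D$ and $\T$ are taken against the normalized area and length measures. Let $G_a(z)=\log|(1-\ov az)/(z-a)|^2$, and let $P_a$ be the Poisson kernel. Green's formula reads
\begin{equation}\label{green}
\int_\D G_au_{z\ov z}=\int_\T P_au-u(a),\qquad \int_\D(1-|z|^2)u_{z\ov z}=\int_\T u-\int_\D u.
\end{equation}
It applies to $u=\vp\circ f$, if $\vp$ is smooth and $f$ has finite area. We use three standard facts.

\begin{itemize}
\item[(i)] If $f$ has small area on a disc of radius $r$, then at the center $|f'|^2$ is at most $Cr^{-2}$ times that area \cite[\S4.3]{MS}. This rests on a Bochner inequality, so it holds for orbifolds and for maps to the Poincar\'e disc.

\item[(ii)] Let $f$ be a disc of class $W^{1,3}$, and let $h$ be a smooth Hermitian metric on $T^*\Y$. Then $f^*T\Y$ has a holomorphic frame $S=(s_1,\dots,s_n)$ on $\ov\D$, of class $W^{1,3}$, with $\sum s_i\otimes\ov{s_i}=h\circ f$ on $\T$. Every holomorphic $W^{1,3}$ section $s$ is the derivative at $\tau=0$ of a holomorphic family $f_\tau$ of $W^{1,3}$ discs. See \cite[\S4]{O1}, \cite{Iw} and \cite[Theorem 1.1]{F1}. The first statement concerns only the bundle $f^*T\Y$. For the second, in the orbifold case we deform the lift $(f,S)$ in the frame bundle of $\Y$, which is a manifold.

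\item[(iii)] For such a family and a closed real $(1,1)$-form $\beta$, local potentials give
$$\partial_\tau\beta(f',f')=\partial_z\beta(s,f'),\qquad \partial_\tau\partial_{\ov\tau}\beta(f',f')=\partial_z\partial_{\ov z}\beta(s,s).$$
The function $\beta(f_\tau',f_\tau')$ depends smoothly on $\tau$ in $L^{3/2}$.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{onestep}]
Fix $r_0<1$ so close to $1$ that $\dist(\gamma(z),\Sigma\cup\partial B)>2\delta$ for $|z|\geq r_0^2$. Let $K$ be the set of points of $B$ at distance at least $\delta$ from $\Sigma\cup\partial B$. Take the metric on $\mathcal O(E)$ given by (b), with curvature $\theta$, normalized so that $\lambda=\log|s_E|^2\leq-1$. Thus $\ddb\lambda=-\theta$ off $E$. After rescaling $\omega$, there is $c_0$ such that at each point of
$$U=\{\lambda\leq-c_0\}\cap\pi^{-1}(K)$$
we have $\theta\leq-2\omega$ on a two-dimensional subspace of $\ker d\pi$.

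A \emph{pair} $(\rho,f)$ consists of $\rho\in[r_0,1]$ and an admissible disc $f$ such that
$$e(z)=\delta^{-1}\big(\pi f(z)-\gamma(\rho z)\big)$$
maps $\D$ into $\D$. Then $\pi f(z)\in K$ for $|z|\geq r_0$. By Rouch\'e's theorem, for any holomorphic $e:\D\to\D$ the function $\gamma(\rho z)+\delta e(z)$ takes each value in $\Sigma$ exactly once, and does so in $\{|z|<r_0\}$. If $r<1$ and $r\rho\geq r_0$, the \emph{dilation} $(r\rho,f(r\,\cdot))$ is a pair, with $e$ replaced by $e(r\,\cdot)$. Put
$$J_0(\rho,e)=A(1-\rho)+\int_\T\frac1{1-|e|^2},$$
where $A$ is so large that $A(1-r_0)$ exceeds by more than $2$ the value of $J_0$ at the given good disc, with $\rho=1$. The integral equals $\sum_{l\geq0}\|e^l\|^2_{H^2}$, so $J_0$ is lower semicontinuous under locally uniform convergence.

Let $\mathcal L$ be the set of locally uniform limits of sequences $(\rho_j,e_j)$, coming from pairs such that $f_j$ avoids $E$ on $\{|z|\leq r_j\}$, with $r_j\to1$. It is compact. Let $(\rho_*,e_*)$ minimize $J_0$ on $\mathcal L$, with value $J_*$; then $\rho_*>r_0$. We will prove that
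\begin{equation}\label{goal}
e_*=0.
\end{equation}
Dilating an approximating sequence then gives good discs with $\pi f$ uniformly close to $\gamma(r\rho_*z)$. Since $r$ and $r_0$ can be taken arbitrarily close to $1$, this proves the lemma.

\medskip
\noindent{\bf Step 1. Extremal discs.}
Fix $z_1\in\D$ and an integer $j\geq1$. Put
$$\kappa=1-|z_1|^2,\qquad g=1-|z|^2+\kappa G_{z_1},\qquad w=1+\kappa P_{z_1},$$
so that $1\leq w\leq5$. Let
$$J_1(\rho,e)=J_0(\rho,e)+\int_{|z|<1/2}|e-e_*|^2.$$
By dilation there is a pair $(\hat\rho,\hat f)$ with $\hat f$ good, $\sup|\hat e|<1$ and $J_1\leq J_*+1/j$. Choose $\ell<-c_0-1$ such that $\lambda\circ\hat f>\ell+1$. Let $\chi$ be a smooth convex nondecreasing function, with $\chi(x)=x$ for $x\geq\ell+1$ and $\chi(x)=\ell$ for $x\leq\ell-1$. Then $\chi(\lambda)$ is smooth on $\Y$, and $\lambda\leq\chi(\lambda)<0$.

For a disc of finite area define
$$\nu(a)=\int_\D G_a\,\theta(f',f')+\int_\T P_a\,\chi(\lambda\circ f)-\lambda(f(a)).$$
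By the Poisson-Jensen formula and $\chi(\lambda)\geq\lambda$, the function $\nu$ is the sum of $\sum_{x\in f^*E}G_x$ and a nonnegative harmonic function. It vanishes for $\hat f$. Next put
$$\mu=|f'|^2+\frac{|e'|^2}{(1-|e|^2)^2},\qquad R=\int_\D\mu+\int_\D\int_\D G_a(z)|f'(a)|^2|f'(z)|^2,$$
and, for parameters $\Lambda,\eta,\ve>0$,
\[\begin{split}
V&=1+\int_\D g|f'|^2-\int_\T w\,\chi(\lambda\circ f)+\Lambda\nu(z_1)+\eta R,\\
J&=J_1+\ve^2\log V.
\end{split}\]
All the terms of $V$ are nonnegative. We will always have $\eta R(\hat f)\leq1$, so we can fix $\ve\leq1/j$, independently of $\Lambda$ and $\eta$, such that $J(\hat\rho,\hat f)\leq J_*+2/j$. Every pair with $J\leq J_*+2$ has $\rho>r_0$ and $V\leq V_{\max}=\exp((J_*+2)/\ve^2)$. We fix $\Lambda\geq jV_{\max}$ with $\Lambda P_{z_1}\geq w$ on $\T$. Such pairs then satisfy
\begin{equation}\label{nu}
\nu(z_1)\leq1/j.
\end{equation}

The functional $J$ attains its minimum among pairs with $R<\infty$. Indeed, $R$ is bounded along a minimizing sequence. Because of the double integral, no weak limit of the measures $|f'|^2$ has an atom in $\D$. By (i), a subsequence converges locally uniformly, and the limit is an admissible disc. The nonnegative integrals and $-\lambda(f(z_1))$ are lower semicontinuous. By \eqref{green}, the remaining terms are integrals over $\D$ of smooth forms against weights which vanish on $\T$, plus interior values of smooth functions. These converge because the area is bounded.

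Let $(\rho,f)$ be a minimizer, and compare it with its dilation by $r$. The double integral and $\int_\T(1-|e|^2)^{-1}$ do not increase. The term $\int_\D\mu$ decreases by $\int_{r<|z|<1}\mu$. Every other term changes by $O(1-r)$, as one sees using \eqref{green} again. Minimality gives $\int_{r<|z|<1}\mu=O(1-r)$, so $\mu=O((1-|z|)^{-1})$ by (i). Summing over dyadic annuli gives $\mu^{1/2}\in L^3$. Hence $f$ is of class $W^{1,3}$ and $\sup|e|<1$. In particular, small deformations as in (ii), with $\rho$ fixed, are still pairs.

Finally, the minimum $J(\eta)$ is monotone in $\eta$ and bounded below. At a minimizer we have $J(\eta)-J(\eta/2)\geq\ve^2\eta R/(2V_{\max})$. Therefore
\begin{equation}\label{eta}
\eta R\to0\quad\text{as }\eta\to0.
\end{equation}

\medskip
\noindent{\bf Step 2. The second variation.}
From now on $C,c>0$ denote constants which depend on none of $z_1$, $j$ and $\eta$, unless we say otherwise. Put $t=\ve^2/V\leq1$, evaluated at the minimizer, and
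$$\Theta=\theta+\ddb\chi(\lambda)=(1-\chi')\theta+\chi''|\partial\lambda|^2,$$
$$\beta_\zeta=w(\zeta)(\omega+\theta)+\big(\Lambda P_{z_1}(\zeta)-w(\zeta)\big)\Theta,\qquad\zeta\in\T.$$
By (iii) and \eqref{green}, along a deformation with derivative $s$ we have
\begin{equation}\label{levi}
V_{\tau\ov\tau}=\int_\T\beta_\zeta(s,s)-\int_\D|s|^2-\kappa|s(z_1)|^2+\eta R_{\tau\ov\tau}.
\end{equation}

We now choose the boundary metric. On $\pi^{-1}(K)\setminus U$ we have $\Theta=0$, so $\beta_\zeta\leq C\omega$. At each point of $U$ there is a vector $v\neq0$ in $\ker d\pi$ with $\theta(v,v)\leq-2|v|^2$ and $\chi''|\partial\lambda(v)|^2=0$. It satisfies $\beta_\zeta(v,v)\leq-|v|^2$ for all $\zeta$. By a partition of unity, there is a smooth semipositive tensor $h_1$, a finite sum of terms $v\otimes\ov v$ with $d\pi(v)=0$, such that $\tr{h_1}{\beta_\zeta}\leq0$ everywhere and $\tr{h_1}{\beta_\zeta}<0$ on $U$.

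Let $h_0$ be the metric on $T^*\Y$ dual to $t\omega+|d\pi|^2$, and put $h=h_0+Mh_1$. We have $\det h_0\geq ct^{1-n}$, where determinants are taken relative to $\omega$. Taking $M$ large makes the trace of $\beta_\zeta$ negative and $\det h$ as large as we like on $U$. So on $\pi^{-1}(K)$ we get
\begin{equation}\label{metric}
t\,\tr{h}{\beta_\zeta}\leq C,\qquad|d\pi|_h\leq1,\qquad m\log\det h+N\chi(\lambda)\geq m\log t^{1-n}-C.
\end{equation}
As $t\geq\ve^2/V_{\max}$, we can choose $M$ independently of $\eta$.

Let $S$ be the frame given by (ii), and put $\alpha=(\alpha_1,\dots,\alpha_n)$ with $\alpha_i=d\pi(s_i)$. These are holomorphic functions, and $|\alpha|\leq1$ on $\T$, hence on $\D$. Let $k$ be the outer function with $k(0)>0$ and $|k|=(1-|e|^2)^2$ on $\T$; it is of class $W^{1,3}$. We deform $f$ in the directions $s=pks_i$, where $p$ is one of the functions
$$1,\ z,\ \dots,\ z^j,\ \frac{\sqrt\kappa}{1-\ov{z_1}z},$$
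all of which have $\int_\T|p|^2=1$. We claim that, summing over $i$,
\begin{equation}\label{claim}
\sum_iR_{\tau\ov\tau}\leq C'(1+R),
\end{equation}
where $C'$ may depend on $z_1$ and $j$, but not on $\eta$. This is proved in Step 5. By \eqref{eta}, we can then fix $\eta$ so small that $\eta\sum_iR_{\tau\ov\tau}\leq1$ for all these $p$.

The derivative of $e$ in the direction $pks_i$ is $\delta^{-1}pk\alpha_i$. The Levi form of $(1-|e|^2)^{-1}$ is at most $2(1-|e|^2)^{-3}$, so $\sum_i(J_1)_{\tau\ov\tau}\leq C$. At the minimum,
$$0\leq J_{\tau\ov\tau}=(J_1)_{\tau\ov\tau}+tV_{\tau\ov\tau}-\ve^2|V_\tau/V|^2.$$
Summing over $i$ and using \eqref{levi} and \eqref{metric}, we obtain
\begin{equation}\label{basic}
t\int_\D|pkS|^2+t\kappa|pkS|^2(z_1)+\ve^2\sum_i|V_\tau/V|^2\leq C.
\end{equation}
The first and the last choice of $p$ give
\begin{equation}\label{upper}
t\int_\D|kS|^2\leq C,\qquad t|kS|^2(z_1)\leq C.
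\end{equation}
Moreover $J_\tau=0$, so \eqref{basic} gives $|(J_1)_\tau|=\ve^2|V_\tau/V|\leq C\ve$. Let $\xi=\ov ek(1-|e|^2)^{-2}$ on $\T$, so that $|\xi|\leq1$. For $0\leq l\leq j$ the last bound reads
\begin{equation}\label{first}
\left|\int_\T\xi\alpha_iz^l+\int_{|z|<1/2}\ov{(e-e_*)}\,k\alpha_iz^l\right|\leq C/j.
\end{equation}

\medskip
\noindent{\bf Step 3. Lower bounds for $\alpha$.}
We now let $j\to\infty$, keeping $z_1$ fixed. By \eqref{nu}, the minimizers avoid $E$ on discs which exhaust $\D$. By Harnack's inequality, $\nu\to0$ locally uniformly. So every limit of $(\rho,e)$ lies in $\mathcal L$ and has $J_1\leq J_*$. It follows that $(\rho,e)\to(\rho_*,e_*)$ and $J_0(\rho,e)\to J_*$.

Each term of $\sum_l\|e^l\|^2_{H^2}$ is lower semicontinuous, so each converges. In particular $e\to e_*$ in $L^2(\T)$. Since $\int_\T(1-|e|^2)^{-1}$ is bounded, $\log(1-|e|^2)$ converges in $L^2(\T)$, and so does its conjugate function. Hence $k\to k_*$ locally uniformly and $\xi\to\xi_*$ in $L^1(\T)$, where $k_*$ and $\xi_*$ are defined from $e_*$. Along a subsequence, $\alpha$ converges locally uniformly, and weakly on $\T$, to some $\alpha_*$ with $|\alpha_*|\leq1$. Put $\phi=\gamma(\rho_*z)+\delta e_*$, which is the limit of $\pi f$.

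By (c), the $\sigma_is_E^N/(\det S)^m$ are holomorphic sections of $f^*\mathcal O(NE)$. So the function
$$u=\log\frac{e^{N\lambda}\sum|\sigma_i|^2}{|\det S|^{2m}}$$
satisfies $u_{z\ov z}\geq-N\theta(f',f')$, and $u\leq C-m\log\det h$ on $\T$. By \eqref{green} and the definition of $\nu$,
$$m\log|\det S(a)|^2\geq\log\sum|\sigma_i|^2(f(a))-N\nu(a)+\int_\T P_a\big(m\log\det h+N\chi(\lambda)\big)-C.$$
Together with \eqref{metric} and (c), this shows that for every compact $K'\subset B\setminus\Sigma$,
\begin{equation}\label{det}
t^{n-1}|\det S(a)|^2\geq c(K')>0\quad\text{if }\pi f(a)\in K'\text{ and }\nu(a)\leq1.
\end{equation}

Hadamard's inequality gives $|d\pi|\,|\det S|\leq|\alpha|\,|S|^{n-1}$, and $|d\pi|$ is bounded below over $K'$. If $\phi(z_1)\notin\Sigma$, we combine this at $z_1$ with \eqref{upper} and \eqref{det}. The powers of $t$ cancel, and we get $\alpha_*(z_1)\neq0$. If $|z_1|\geq r_0$ we can take $K'=K$, and so
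\begin{equation}\label{lower}
|\alpha_*(z_1)|\geq c\,|k_*(z_1)|^{n-1}\quad\text{if }|z_1|\geq r_0,
\end{equation}
with $c$ independent of $z_1$.

To treat the points of $\phi^{-1}(\Sigma)$, write $f'=\sum q_is_i$ with $q=(q_i)$ holomorphic. Then $\sum\alpha_iq_i=(\pi f)'$. Fix an annulus $\mathcal R=\{r_0\leq|z|\leq r_1\}$, with $r_0<r_1<1$. For $j$ large, \eqref{det} holds on $\mathcal R$ with $K'=K$. So on $\mathcal R$ the determinant of $S$ in the metric $t\omega+|d\pi|^2$ is bounded below. The functions $\alpha$ and $(\pi f)'$ are bounded on $\mathcal R$, and Cramer's rule in this metric gives
$$|q|\leq C(1+\sqrt t\,|S|)^{n-1}(1+\sqrt t\,|f'|).$$
Now $t\int_{\mathcal R}|f'|^2\leq CtV=C\ve^2$. Also $t\int_{\mathcal R}|S|^2$ is bounded by \eqref{upper}, because $k\to k_*$ and $k_*$ has no zeros. By H\"older's inequality, $\int_{\mathcal R}|q|^{2/n}$ is bounded. Since $|q|^{2/n}$ is subharmonic, $q$ is bounded on $\{|z|\leq r_0\}$, uniformly in $j$. Hence $\alpha_*$ does not vanish at any point of this disc where $\phi'\neq0$. This includes the points of $\phi^{-1}(\Sigma)$, which are simple.

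We have shown that $\alpha_*(z_1)\neq0$ in every case.

\medskip
\noindent{\bf Step 4. Conclusion.}
Passing to the limit in \eqref{first} gives $\int_\T\xi_*\alpha_{*i}z^l=0$ for all $l\geq0$. So $\xi_*\alpha_*$ is the boundary value of a holomorphic map $F:\D\to\C^n$, with $|F|\leq1$ and $F(0)=0$. Consequently $\xi_*$ is the boundary value of a quotient $\Xi$ of two bounded holomorphic functions, and $F=\Xi\alpha_*$.

Such a quotient is determined by its boundary values. Since $\xi_*$ depends only on $e_*$, the function $\Xi$ does not depend on $z_1$. We may therefore let $z_1$ vary. By Step 3, $\Xi$ is holomorphic at every $z_1\in\D$, and the choice $z_1=0$ gives $\Xi(0)=0$. By \eqref{lower}, the function $\Xi k_*^{n-1}$ is bounded on $\{|z|\geq r_0\}$, hence on $\D$.

Since $k_*$ is outer, $H=e_*\Xi/k_*$ belongs to the Smirnov class. On $\T$ we have
$$H=\frac{|e_*|^2}{(1-|e_*|^2)^2}\geq0,$$
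and $\int_\T H^{1/2}\leq J_*$. So $H$ lies in the Hardy space of exponent $1/2$. A function in this space with nonnegative boundary values is constant, by Neuwirth-Newman \cite{NN}. As $H(0)=0$, we get \eqref{goal}.

\medskip
\noindent{\bf Step 5. Proof of \eqref{claim}.}
Here constants denoted by $C'$ are independent of $\eta$. Let $I$ be the double integral in $R$. For a deformation with derivative $s$, put $b=\omega(s,f')$, and let $v$ be the Green potential of $\partial_zb$. Integrating by parts,
$$\int_\D|v_{\ov z}|^2=\int_\D\ov v\,\partial_zb=-\int_\D b\,\ov{v_{\ov z}},$$
so $\int_\D|v_{\ov z}|^2\leq\int_\D|s|^2|f'|^2$. By (iii) and \eqref{green},
\[\begin{split}
I_{\tau\ov\tau}&=2\int_\D\left(\int_\T P_a|s|^2-|s(a)|^2\right)|f'(a)|^2+2\int_\D|v_{\ov z}|^2\\
&\leq2\sup_\T|s|^2\int_\D|f'|^2.
\end{split}\]
For $s=pks_i$ this is at most $C'R$.

By (iii), the sum over $i$ of the Levi forms of $\int_\D\mu$ equals $\int_\D\psi_{z\ov z}$, where
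$$\psi=\sum_i|pks_i|^2+\frac{|pk\alpha|^2}{\delta^2(1-|e|^2)^2}.$$
Let $u_0\geq0$ be the Green potential of $\mu$. The metric $\tilde h=(1-|e|^2)^4\,h\circ f$ on $f^*T^*\Y$ has curvature bounded by $C'\mu$. Let $\vartheta$ be a section with constant coefficients in the frame dual to $kS$. Then $(\log|\vartheta|^2_{\tilde h})_{z\ov z}\geq-C'\mu$, and on $\T$ the function $|\vartheta|^2_{\tilde h}$ equals the constant $\sum|\vartheta(ks_i)|^2$. Therefore
$$\sum_iks_i\otimes\ov{ks_i}\geq e^{-C'u_0}\,\tilde h\quad\text{on }\D.$$
It follows that $\psi\geq e^{-C'u_0}\psi_0\geq\psi_0-C'u_0$, with $\psi=\psi_0$ on $\T$, where
$$\psi_0=|p|^2\left((1-|e|^2)^4\,\tr{h}{\omega}+\delta^{-2}(1-|e|^2)^2|d\pi|^2_h\right).$$
From this formula, $|(\psi_0)_{z\ov z}|\leq C'(1+\mu)$. The function $\psi-\psi_0+C'u_0$ is nonnegative, vanishes on $\T$, and has integrable Laplacian. So the integral of its Laplacian is nonpositive, and we conclude that
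$$\int_\D\psi_{z\ov z}\leq\int_\D(\psi_0)_{z\ov z}+C'\int_\D\mu\leq C'(1+R).$$
This proves \eqref{claim}, and with it Lemma \ref{onestep} and Proposition \ref{key}.
\end{proof}

\end{document}
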